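\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\clip}{clip}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cP}{\mathcal P}\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{\bf Exact Moment Conditions and Efficient Bootstrap Inference for Dynamic Panel Data Models with Common Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

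\begin{document}
\maketitle

\begin{abstract}
We consider linear panel data models with $R$ unobserved common factors and weakly exogenous regressors whose dynamics are left unspecified. We characterize all moment conditions that are exactly free of the factors, the loadings and the feedback process: they are generated by determinants of order $R+1$. A wild bootstrap test built on these moments has asymptotically exact size as $N\to\infty$, uniformly over the number of periods $T>R$, the strength of the factors and the regressor process. With $R$ strong factors, the associated estimator has the limiting variance of least squares and no asymptotic bias, at whatever relative rate $N$ and $T$ diverge. Under normality the test then attains the power envelope. For fixed $T$ it has the local power of quasi-differenced instrumental variables, and we show that one redundant factor can deprive every valid test of power at this scale.
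\end{abstract}

\section{Introduction}

Panel regressions in macroeconomics and finance often combine three features: unobserved shocks common to all $N$ units, regressors that respond to past outcomes, and a number of periods $T$ that bears no particular relation to $N$. The common shocks are usually handled by the common correlated effects (CCE) estimator of Pesaran (2006) or the least squares (LS) estimator of Bai (2009). In general both carry a ``Nickell bias'' of order $1/T$ and a factor-estimation bias of order $1/N$. The standard corrections remove the leading terms and are justified when $N$ and $T$ are proportional; see Moon and Weidner (2017).

Juodis, Stauskas and Tromp (2026) ask whether the bootstrap can take over this task. With $N$ and $T$ proportional, and under the CCE rank condition, they show that the recursive-design wild bootstrap of Gon\c{c}alves and Kaffo (2015) is valid for the pooled CCE estimator in a pure autoregression. Once further regressors are present and held fixed, it reproduces neither the bias nor the variance in full. The question behind their paper therefore remains. Is there a procedure that leaves the regressors unmodelled, is valid in short and long panels alike, and gives up no precision?

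Existing answers are partial. The methods of Holtz-Eakin, Newey and Rosen (1988), Ahn, Lee and Schmidt (2013), and Hayakawa and Yamagata (2026) are developed for fixed $T$. The correction of De Vos and Everaert (2021) requires strictly exogenous covariates. The likelihood approach of Bai (2024) covers short and long panels, but it specifies linear equations for the regressors and its large-$T$ theory restricts the growth of $N$ relative to $T$. Armstrong, Weidner and Zeleneev (2025) allow for weak factors, but exclude feedback. The closest earlier work is Juodis and Sarafidis (2022), whose quasi-differenced U-statistics are free of incidental parameter bias for any $T$, and who also discuss identification-robust tests. To our knowledge, their estimators have not been shown to reach the precision of LS.

In this paper we answer the question affirmatively. Theorem \ref{th:exact} describes every function of the data that has mean zero for all factors, loadings and feedback processes. All such functions are built from determinants of current and future residuals. Theorem \ref{th:size} shows that a wild bootstrap applied to a determinantal score has a size error of order $N^{-1/3}$, up to a factor that can be taken polylogarithmic. The bound does not depend on $T$. It needs no rank condition, no lower bound on the strength of the factors, and no stationarity or moment condition on the regressors. Theorem \ref{th:long} shows that this robustness is asymptotically free when there are $R$ strong factors. As $\min(N,T)\to\infty$ along any path, the root of the same score behaves like the LS estimator with both biases removed. Under normality, no valid test has greater local power. Theorem \ref{th:short} covers fixed $T$.

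The power results require the number of factors to be correct. If it is overstated, the test keeps its size but may be uninformative. For fixed $T$ we prove that a loss of the parametric rate is then unavoidable for every valid test.

Several ingredients are borrowed. Differencing against future periods goes back to Holtz-Eakin et al.\ (1988) and Arellano and Bover (1995), and Hayakawa (2009) pairs it with instruments purged of the past. With one factor our determinants are the $2\times2$ cross-differences that underlie Juodis and Sarafidis (2022), and that Jochmans (2017) uses for multiplicative two-way effects. Theorem \ref{th:exact} is in the spirit of Bonhomme (2012) and Bonhomme, Dano and Graham (2025), who treat individual effects. Sturma, Drton and Leung (2024) show that averaging an unbiased kernel over relatively few subsamples protects tests of polynomial constraints against singularities. The bootstrap is a score bootstrap in the sense of Kline and Santos (2012).

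Section \ref{s:model} sets out the model and the determinantal transformation. Section \ref{s:boot} gives the procedure and the main results. Section \ref{s:practice} turns to their use in practice, and Section \ref{s:end} lists open questions. All proofs are in the Appendix.

\section{Dynamic linear regression with common factors and feedback}\label{s:model}

\subsection{The model}

For $i=1,\ldots,N$ and $t=1,\ldots,T$, let
\begin{equation}\label{eq:model}
y_{i,t}=\delta_0'w_{i,t}+\gamma_i'f_t+\eps_{i,t}.
\end{equation}
The $K\times1$ vector $w_{i,t}$ may contain lags of $y_{i,t}$ and any other predetermined variables. The loadings $\gamma_i$ and the factors $f_t$ are unobserved $R\times1$ vectors, $R\ge1$. Some of their elements may be small or zero, so $R$ is only an upper bound on the number of factors. Additive unit and time effects count as one factor each. We write $u_{i,t}(\delta):=y_{i,t}-\delta'w_{i,t}$, and omit the argument when $\delta=\delta_0$.

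Let $\cC$ be the $\sigma$-field of common shocks, with respect to which the whole path of $f_t$ is measurable. Let $\eta_i$ collect the time-invariant characteristics of unit $i$, observed or not, including $\gamma_i$ and any pre-sample data. The information on unit $i$ just before $y_{i,t}$ is realized is
\[
\cF_{i,t}:=\cC\vee\sigma(\eta_i,\,w_{i,1},\ldots,w_{i,t},\,y_{i,1},\ldots,y_{i,t-1}).
\]
The regressors are weakly exogenous in the sense that $E[\eps_{i,t}\mid\cF_{i,t}]=0$.

For a group of $n$ units, $u_t(\delta)$ and $\eps_t$ ($n\times1$), $W_t$ ($n\times K$) and $\Gamma$ ($n\times R$) stack the units in rows. For a set of periods $\cI$, the matrix $U_\cI(\delta)$ has columns $u_t(\delta)$ and $F_\cI$ has rows $f_t'$, $t\in\cI$. We use $\|\cdot\|$ for the Frobenius norm, $\|\cdot\|_p$ for the $L^p$ norm, $X^+$ for the Moore--Penrose inverse, and $M_X:=I-XX^+$.

\subsection{Determinantal differencing}

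Suppose first that $R=1$, and take two units $i,j$ and two periods $t<s$. The determinant $u_{i,t}u_{j,s}-u_{i,s}u_{j,t}$ is linear in the residuals of each period. Its expectation given the information at $t$ is therefore $\gamma_if_t\gamma_jf_s-\gamma_if_s\gamma_jf_t=0$. Nothing has been estimated, and the size of the factor plays no role.

For general $R$, take a group of $n$ units, a \emph{main window} $\cM$ of consecutive periods, and a \emph{lead window} $\cL$ of at least $R$ periods that follows it. Given weight matrices $A$ ($n\times R$) and $B$ ($|\cL|\times R$), define
\begin{equation}\label{eq:Q}
\Lambda(\delta):=U_\cL(\delta)B,\qquad J(\delta):=A'\Lambda(\delta),\qquad
Q(\delta):=\det(J(\delta))\,I_n-\Lambda(\delta)\adj(J(\delta))A',
\end{equation}
where $\adj$ denotes the adjugate. Here $\Lambda$ is a proxy for the loadings formed from future residuals, and $A$ acts as an instrument for it. For every $\delta$ and all $z,u\in\mathbb R^n$,
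\begin{equation}\label{eq:ident}
Q\Lambda=0,\qquad A'Q=0,\qquad z'Qu=\det\big([z,A]'[u,\Lambda]\big).
\end{equation}
Given $n\times K$ instrument matrices $Z_t$, the \emph{determinantal score} is
\begin{equation}\label{eq:score}
\sum_{t\in\cM}Z_t'\,Q(\delta)\,u_t(\delta).
\end{equation}
It is a polynomial in $\delta$ of degree at most $R+1$. By \eqref{eq:ident} and the Cauchy--Binet formula, its $t$th term is a linear combination of the minors of order $R+1$ of $[u_t(\delta),U_\cL(\delta)]$. Dividing $Q$ by $\det J$ would give an ordinary instrumental variables projection. We do not divide, because that would destroy exact unbiasedness.

\section{Determinantal wild bootstrap}\label{s:boot}

\subsection{Implementation}

A \emph{design} sets aside a possibly empty set of pilot units and forms $G$ disjoint groups of $n\ge K+R$ other units. It also selects one or more disjoint blocks of consecutive periods, each consisting of a main window and a lead window. A group observed over a block is a \emph{tile}, and each tile has its own weights. The design is \emph{$\ell$-admissible} if the following hold.
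\begin{enumerate}
\item[(i)] $n\le\ell$, $G\ge N/\ell$, and no block is longer than $\ell$.
\item[(ii)] $B$ is computed from the pilot units. $Z_t$ is computed from the pilot units and the observed part of $\cF_{i,t}$ for the units in the group. The same holds for $A$, with $t$ the first period of the block.
\item[(iii)] $Z_t'A=0$, and all singular values of $Z_t$, $A$ and $B$ lie in $[1/\ell,\ell]$.
\end{enumerate}
Condition (iii) can always be enforced. We write $\clip(X)$ for the matrix obtained by moving each singular value of $X$ to the nearest point of $[1/\ell,\ell]$. When $X=M_AX$, its left singular vectors are chosen orthogonal to $A$.

\begin{algorithm}[Test of a value $\delta$]\label{al:test}\leavevmode
\begin{enumerate}
\item[\textsc{Step} 1.] Compute the score $S_{g,b}(\delta)$ in \eqref{eq:score} for each group $g$ and block $b$. Set $S_g(\delta):=\sum_bS_{g,b}(\delta)$.
\item[\textsc{Step} 2.] Set $S(\delta):=\sum_gS_g(\delta)$, $\widehat\Omega(\delta):=\sum_gS_g(\delta)S_g(\delta)'$ and $\cT(\delta):=S(\delta)'\widehat\Omega(\delta)^+S(\delta)$.
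\item[\textsc{Step} 3.] Draw independent Rademacher weights $\omega_g^*$. Define $\cT^*(\delta)$ as in Step 2, with $\sum_g\omega_g^*S_g(\delta)$ in place of $S(\delta)$.
\item[\textsc{Step} 4.] Report $\widehat p(\delta):=\mathbb P^*(\cT^*(\delta)\ge\cT(\delta))$, where $\mathbb P^*$ is conditional on the data.
\end{enumerate}
\end{algorithm}

The confidence set at level $1-\alpha$ is $\{\delta:\widehat p(\delta)>\alpha\}$. The weights matter only for power. The next algorithm chooses them for long panels, given an integer $m\ge K+R$.

\begin{algorithm}[Weights and estimator for long panels]\label{al:long}\leavevmode
\begin{enumerate}
\item[\textsc{Step} 1.] From the first $N_0$ units, obtain preliminary estimates $\widetilde\delta$ and $\widehat F=[\widehat f_1,\ldots,\widehat f_T]'$.
\item[\textsc{Step} 2.] Split the other units into consecutive groups of size $m$. Split the periods into blocks with $|\cM|=m^3$ and $|\cL|=m^2$. Drop any remainders and set $\ell=m^4$.
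\item[\textsc{Step} 3.] Use the first block only to form weights. For every later tile, let $\cP$ be the main window of the preceding block, and set
\begin{align*}
\widehat\Gamma&:=U_\cP(\widetilde\delta)\widehat F_\cP(\widehat F_\cP'\widehat F_\cP)^+,\qquad
A:=\clip\big(\widehat\Gamma(\widehat\Gamma'\widehat\Gamma)^+\big),\qquad
B:=\clip\big(\widehat F_\cL(\widehat F_\cL'\widehat F_\cL)^+\big),\\
Z_t&:=\clip\Big(M_A\Big[W_t-\sum_{s\in\cP}W_s\,\widehat f_s'(\widehat F_\cP'\widehat F_\cP)^+\widehat f_t\Big]\Big).
\end{align*}
\item[\textsc{Step} 4.] Let $\widehat\delta$ be a root of $S(\delta)=0$ nearest to $\widetilde\delta$, or $\widetilde\delta$ if there is no root.
\end{enumerate}
\end{algorithm}

The \emph{short-panel design} needs no pilot. It uses groups of size $m$, $\ell=m^4$, and a single block in which $\cL$ consists of the last $R$ periods and $\cM$ of all the others. Take observed instruments $a_i\in\mathbb R^R$ and $z_{i,t}\in\mathbb R^K$ that are measurable with respect to $\cF_{i,1}$ and $\cF_{i,t}$, and stack them within a group as $a$ and $z_t$. The weights are $B=I_R$, $A=\clip(a/m)$ and $Z_t=\clip(M_Az_t)$.

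\subsection{Assumptions}

Throughout, $R$ and $K$ are fixed and $\Delta$ is a finite constant. Validity of the test rests on the first assumption alone.

\begin{assumption}\label{as:1}
(a) Conditional on $\cC$, the variables $(\eta_i,(w_{i,t},y_{i,t})_{t\le T})$ are independent over $i$; (b) $E[\eps_{i,t}\mid\cF_{i,t}]=0$ and $E[\eps_{i,t}^2\mid\cF_{i,t}]\ge1/\Delta$; (c) $E|\gamma_i'f_t+\eps_{i,t}|^{4R+4}\le\Delta$.
\end{assumption}

Assumption \ref{as:1} allows for fixed or random loadings and for heteroskedasticity of unknown form. The regressors may be discrete, heavy-tailed, integrated or explosive. They may depend on further factors, and they may respond to the unit's past in any way. The next two assumptions are used only for efficiency in long panels.

\begin{assumption}\label{as:2}
We have $w_{i,t}=\Pi_i'f_t+\Psi_t'\gamma_i+v_{i,t}$, where $\Pi_i$ is part of $\eta_i$ and $\Psi_t$ is $\cC$-measurable. For each $p\ge2$ there is a constant $\Delta_p$ such that the following hold for all $i$, $t$ and all sets $\cI$ of consecutive indices.
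\begin{enumerate}
\item[(a)] The $L^p$ norms of $\eps_{i,t}$, $v_{i,t}$, $\gamma_i$, $\Pi_i$, $f_t$ and $\Psi_t$ are at most $\Delta_p$.
\item[(b)] $\|\sum_{t\in\cI}f_t(\Psi_t'\gamma_i+v_{i,t})'\|_p\le\Delta_p|\cI|^{1/2}$ and $\|\sum_{i\in\cI}\gamma_iv_{i,t}'\|_p\le\Delta_p|\cI|^{1/2}$.
\item[(c)] Each of $|\cI|^{-1}\sum_{t\in\cI}f_tf_t'$ and $|\cI|^{-1}\sum_{i\in\cI}\gamma_i\gamma_i'$ has an eigenvalue below $1/\Delta$ with probability at most $\Delta_p|\cI|^{-p}$.
\item[(d)] $(NT)^{-1}\sum_{i,t}E[v_{i,t}v_{i,t}'\mid\cC]\to_p\Sigma$ and $(NT)^{-1}\sum_{i,t}E[v_{i,t}v_{i,t}'\eps_{i,t}^2\mid\cC]\to_p\Omega$, where $\Sigma$ and $\Omega$ are non-random and positive definite.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{as:3}
(a) $N_0/N\to0$; (b) for some $\zeta>0$ and some matrix $H$ determined by $\cC$ and the pilot units, $\|H\|+\|H^{-1}\|=O_P(1)$ and
\[
\|\widetilde\delta-\delta_0\|+T^{-1/2}\|\widehat F-FH\|=O_P\big(\min(N,T)^{-\zeta}\big).
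\]
\end{assumption}

Assumption \ref{as:2}(c) says that there are $R$ strong factors. Part (b) says that $v_{i,t}$ is what remains of $w_{i,t}$ after projection on the factors and the loadings. Indeed, by (b) and (c), the regressors after the two sample projections differ from $v_{i,t}$ by a total sum of squares of order $O_P(N+T)$. Hence $\Sigma^{-1}\Omega\Sigma^{-1}$ is the limiting variance of LS in Moon and Weidner (2017). The remainder $v_{i,t}$ may contain further factors, such as the lags of $f_t$ that enter a lagged dependent variable. Assumption \ref{as:3} accepts any polynomial rate, however slow; see Section \ref{s:pilot}.

\subsection{Results}

We first ask which moment conditions exist. Consider one group of $n$ units, with arbitrary dependence inside the group, and let $\xi_t:=(W_1,\ldots,W_t,u_1,\ldots,u_{t-1})$ be its history. Call a real function $\phi$ of $(W_t,u_t)_{t\le T}$ \emph{exact} if $E[\phi]=0$ under every finitely supported distribution such that
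\begin{equation}\label{eq:class}
E[u_t\mid\xi_t]=\mu_t\quad(t\le T),\qquad[\mu_1,\ldots,\mu_T]\text{ is non-random and of rank at most }R.
\end{equation}
The restriction to finite support only serves to avoid integrability conditions.

\begin{theorem}\label{th:exact}
A function $\phi$ is exact if and only if
\begin{equation}\label{eq:char}
\phi=\sum_{t=1}^{T-R}\sum_{\cI,\cJ}\det\big[(u_{i,s})_{i\in\cI,\,s\in\cJ}\big]\;\psi_{t,\cI,\cJ}\big(\xi_t;\,(u_s)_{s\ge t,\,s\notin\cJ}\big),
\end{equation}
where $\cI\subset\{1,\ldots,n\}$ and $\cJ\subset\{t,\ldots,T\}$ range over sets of $R+1$ elements, and each $\psi_{t,\cI,\cJ}$ is arbitrary in $\xi_t$ and affine in each of its other vector arguments.
\end{theorem}

Thus $R+1$ units and $R+1$ periods are necessary and sufficient for a non-zero exact moment. Given the pilot data, each element of the score \eqref{eq:score} has the form \eqref{eq:char}. Our next result turns this into a non-asymptotic bound on the size of the test.

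\begin{theorem}\label{th:size}
There are constants $c=c(R)$ and $C=C(R,K,\Delta)$ such that, for all $N$, all $T\ge R+1$, every $\ell$-admissible design and every data generating process that satisfies Assumption \ref{as:1},
\[
\sup_{0<\alpha<1}\big|\mathbb P(\widehat p(\delta_0)\le\alpha)-\alpha\big|\le C\,\ell^{c}N^{-1/3}.
\]
\end{theorem}

The bound vanishes whenever $\log\ell=o(\log N)$, and it is two-sided. The test is therefore neither oversized nor conservative in the limit, whether the factors are strong, weak or absent. We now show that it is also efficient when they are strong.

\begin{theorem}\label{th:long}
Let Assumptions \ref{as:1}--\ref{as:3} hold and use Algorithm \ref{al:long}. Let $N,T\to\infty$ at arbitrary relative rates, with $m\to\infty$ and $\log m=o(\log\min(N,T))$. Then
\[
\sqrt{NT}\,(\widehat\delta-\delta_0)=\Sigma^{-1}\frac1{\sqrt{NT}}\sum_{i=1}^N\sum_{t=1}^Tv_{i,t}\eps_{i,t}+o_P(1)\;\to_d\;\mathcal N\big(0,\Sigma^{-1}\Omega\Sigma^{-1}\big).
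\]
Moreover, $-(NT)^{-1}\partial S(\widehat\delta)/\partial\delta'\to_p\Sigma$ and $(NT)^{-1}\widehat\Omega(\widehat\delta)\to_p\Omega$. For $\delta_h:=\delta_0+h/\sqrt{NT}$, the statistic $\cT(\delta_h)$ converges to a $\chi^2_K$ distribution with noncentrality $h'\Sigma\Omega^{-1}\Sigma h$, and the bootstrap distribution of $\cT^*(\delta_h)$ converges in probability to the central $\chi^2_K$.
\end{theorem}

No bias term appears and nothing links $N$ to $T$. Either dimension may be exponentially large in the other.

\begin{corollary}\label{co:env}
In Theorem \ref{th:long}, let $\eps_{i,t}$ be $\mathcal N(0,\sigma^2)$ given $\cF_{i,t}$, and let $h\ne0$. Consider any sequence of tests of $\delta=\delta_h$ that, for each $\Delta$, has asymptotic size at most $\alpha$ under Assumption \ref{as:1}. Its limiting rejection probability is at most
\[
\Phi\big(\sqrt{h'\Sigma h}/\sigma-\Phi^{-1}(1-\alpha)\big),
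\]
where $\Phi$ is the standard normal distribution function. The test that rejects when $-h'S(\delta_h)/(h'\widehat\Omega(\delta_h)h)^{1/2}>\Phi^{-1}(1-\alpha)$ satisfies the size requirement and attains this bound.
\end{corollary}

We turn to fixed $T$, with non-random factors and identically distributed units. Let $u_{i,\cL}$ ($R\times1$) and $W_{i,\cL}$ ($R\times K$) hold the residuals and regressors of unit $i$ in the last $R$ periods. If $J_0:=E[a_iu_{i,\cL}']=E[a_i\gamma_i']F_\cL'$ is nonsingular, then $f_t=F_\cL'\theta_t$ for a unique $\theta_t$. Define
\[
\dot\eps_{i,t}:=u_{i,t}-u_{i,\cL}'\theta_t,\qquad
\dot w_{i,t}:=w_{i,t}-W_{i,\cL}'\theta_t,\qquad
\dot z_{i,t}:=z_{i,t}-E[z_{i,t}u_{i,\cL}']J_0^{-1}a_i,
\]
and set $\Sigma_T:=\sum_{t\in\cM}E[\dot z_{i,t}\dot w_{i,t}']$ and $\Omega_T:=\operatorname{Var}(\sum_{t\in\cM}\dot z_{i,t}\dot\eps_{i,t})$.

\begin{theorem}\label{th:short}
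Let $T\ge R+1$ be fixed and let $N\to\infty$.
\begin{enumerate}
\item[(a)] Let Assumption \ref{as:1} hold with $\cC$ trivial. Let the units be identically distributed, with a law that does not depend on $N$ and under which $(a_i,z_{i,t},w_{i,t},u_{i,t})$ has moments of every order. Suppose that $J_0$ and $\Omega_T$ are nonsingular. Use the short-panel design with $m\to\infty$ and $\log m=o(\log N)$. Then $\cT(\delta_0+h/\sqrt N)$ converges to a $\chi^2_K$ distribution with noncentrality $h'\Sigma_T'\Omega_T^{-1}\Sigma_Th$, and its bootstrap distribution converges in probability to the central $\chi^2_K$.
\item[(b)] Let $K=1$. Under $\mathbb P_0$, let $y_{i,t}=\delta_0w_{i,t}+\mu_{i,t}+\eps_{i,t}$, where all $w_{i,t}$ and $\eps_{i,t}$ are independent standard normal, and $(\mu_{i,t})$ is non-random, bounded and of rank at most $R-1$. If $h_N=o(N^{-1/2+1/(4T+4)})$, there are processes $\mathbb P_1$ with slope $\delta_0+h_N$ that satisfy Assumption \ref{as:1} for a fixed $\Delta$, and such that the total variation distance between the laws of the data under $\mathbb P_0$ and $\mathbb P_1$ tends to zero.
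\end{enumerate}
\end{theorem}

When $\Sigma_T$ is nonsingular, the noncentrality in (a) is that of the Wald test based on the quasi-differenced instrumental variables estimator, which uses $a_i$ for the $\theta_t$ and the pooled $z_{i,t}$ for $\delta$. Part (b) shows that, with one redundant factor, no uniformly valid test has power above its level at distance $N^{-1/2}$ from the true slope.

\subsection{Discussion}

The bootstrap studied by Juodis et al.\ (2026) has to reproduce the bias of an estimator. That bias depends on the feedback process, which is switched off when the regressors are held fixed. Algorithm \ref{al:test} also holds the regressors fixed, but its score has no bias to reproduce. The noise from removing the factors is contained in each $S_g$, so the sign changes pick it up automatically.

Exact unbiasedness also explains the absence of rate conditions. In CCE and LS, products of estimation errors have a small non-zero mean, which accumulates over the $NT$ observations. In \eqref{eq:score} any admissible weights give mean zero. The approximation errors of different tiles are then uncorrelated, and it suffices that they are small relative to the noise of a single tile.

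The grouping delivers uniformity over the strength of the factors. Without factors, the score of a tile is a polynomial of degree $R+1$ in the errors and need not be close to normal. Its variance is nevertheless bounded away from zero, and summing over many independent groups restores normality.

\section{Practical implications}\label{s:practice}

\subsection{The pilot estimator}\label{s:pilot}

A poor pilot cannot invalidate the test, since Theorem \ref{th:size} places no condition on it. In particular, cross-sectional averages may be used without any risk to size if the CCE rank condition fails. The LS estimator with $R$ factors satisfies Assumption \ref{as:3} under a non-collinearity condition of the kind used by Moon and Weidner (2015).

\begin{proposition}\label{pr:pilot}
Let Assumptions \ref{as:1} and \ref{as:2} hold and let $N_0=\lceil N^{1/2}\rceil$. Suppose that, with probability tending to one, every linear combination of the $N_0\times T$ pilot regressor matrices with a coefficient vector of unit length is at squared distance at least $N_0T/\Delta$ from all matrices of rank at most $2R$. Then the LS estimator, normalized by $\widehat F'\widehat F/T=I_R$, satisfies Assumption \ref{as:3} with $\zeta=1/8$.
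\end{proposition}

\subsection{The number of factors}

Overstating $R$ is harmless for size, but not for power. Under the process $\mathbb P_0$ of Theorem \ref{th:short}(b), the score has mean zero at every value of $\delta$. One may instead select the number of factors from the pilot units, subject to a fixed upper bound for which Assumption \ref{as:1} holds. The proof of Theorem \ref{th:size} conditions on those units, so its bound then increases only by the probability of selecting too few factors. Theorem \ref{th:long} is unchanged if the selection is consistent. Selection gives up uniformity over weak factors. Zhu (2019) shows that some trade-off of this kind is unavoidable even with strictly exogenous regressors.

\subsection{Extensions}

The proof of Theorem \ref{th:size} uses independence only between groups, and between the groups and the pilot. Within a group it needs only that $\eps_t$ has mean zero and covariance at least $I_n/\Delta$ given the group's history. Clustered errors and spillovers inside groups are therefore allowed. The proof also makes no use of linearity in $\delta$, so the test is valid for any known residual function $u_{i,t}(\delta)$.

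\section{Concluding remarks}\label{s:end}

Determinants remove factors and loadings from a dynamic panel exactly, whatever the feedback. The resulting test is valid for all $T>R$ without bias correction or a rank condition. In long panels with $R$ strong factors it loses no precision relative to LS.

Three questions remain open. First, the window lengths in Algorithm \ref{al:long} were chosen to keep the proofs short, and we have not studied finite-sample performance. Second, our power results are local, and the confidence set may have components away from $\delta_0$. Third, Theorem \ref{th:short}(b) concerns fixed $T$, and does not justify the loss of power under redundant factors in long panels.

\section*{References}
{\small
\begin{description}\setlength{\itemsep}{0pt}
\item Ahn, S.\,C., Y.\,H. Lee and P. Schmidt (2013). Panel data models with multiple time-varying individual effects. \emph{J. Econometrics} 174, 1--14.
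\item Arellano, M. and O. Bover (1995). Another look at the instrumental variable estimation of error-components models. \emph{J. Econometrics} 68, 29--51.
\item Armstrong, T.\,B., M. Weidner and A. Zeleneev (2025). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639.
\item Bai, J. (2009). Panel data models with interactive fixed effects. \emph{Econometrica} 77, 1229--1279.
\item Bai, J. (2024). Likelihood approach to dynamic panel models with interactive effects. \emph{J. Econometrics} 240.
\item Bonhomme, S. (2012). Functional differencing. \emph{Econometrica} 80, 1337--1385.
\item Bonhomme, S., K. Dano and B.\,S. Graham (2025). Moment restrictions for nonlinear panel data models with feedback. arXiv:2506.12569.
\item De Concini, C. and C. Procesi (1976). A characteristic free approach to invariant theory. \emph{Adv. Math.} 21, 330--354.
\item De Vos, I. and G. Everaert (2021). Bias-corrected common correlated effects pooled estimation in dynamic panels. \emph{J. Bus. Econom. Statist.} 39, 294--306.
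\item Erd\H{o}s, L., A. Knowles and H.-T. Yau (2013). Averaging fluctuations in resolvents of random band matrices. \emph{Ann. Henri Poincar\'e} 14, 1837--1926.
\item Gon\c{c}alves, S. and M. Kaffo (2015). Bootstrap inference for linear dynamic panel data models with individual fixed effects. \emph{J. Econometrics} 186, 407--426.
\item Hayakawa, K. (2009). A simple efficient instrumental variable estimator for panel AR($p$) models when both $N$ and $T$ are large. \emph{Econometric Theory} 25, 873--890.
\item Hayakawa, K. and T. Yamagata (2026). A covariance structure approach to identification and estimation in short linear panel regressions with dynamics, endogeneity, and interactive fixed effects. arXiv:2612.21272.
\item Holtz-Eakin, D., W. Newey and H.\,S. Rosen (1988). Estimating vector autoregressions with panel data. \emph{Econometrica} 56, 1371--1395.
\item Jochmans, K. (2017). Two-way models for gravity. \emph{Rev. Econ. Stat.} 99, 478--485.
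\item Juodis, A. and V. Sarafidis (2022). An incidental parameters free inference approach for panels with common shocks. \emph{J. Econometrics} 229, 19--54.
\item Juodis, A., O. Stauskas and S. Tromp (2026). Bootstrap inference for dynamic panel data models with common correlated effects. arXiv preprint.
\item Kline, P. and A. Santos (2012). A score based approach to wild bootstrap inference. \emph{J. Econometric Methods} 1, 23--41.
\item Moon, H.\,R. and M. Weidner (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. \emph{Econometrica} 83, 1543--1579.
\item Moon, H.\,R. and M. Weidner (2017). Dynamic linear panel regression models with interactive fixed effects. \emph{Econometric Theory} 33, 158--195.
\item Pesaran, M.\,H. (2006). Estimation and inference in large heterogeneous panels with a multifactor error structure. \emph{Econometrica} 74, 967--1012.
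\item Rai\v{c}, M. (2019). A multivariate Berry--Esseen theorem with explicit constants. \emph{Bernoulli} 25, 2824--2853.
\item Sturma, N., M. Drton and D. Leung (2024). Testing many constraints in possibly irregular models using incomplete U-statistics. \emph{J. R. Stat. Soc. B} 86.
\item Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? arXiv:1910.10382.
\end{description}}

\appendix
\section{Appendix: Proofs}

\subsection{Preliminaries}

We use three known results.
\begin{enumerate}
\item[(R1)] A polynomial in the entries of a real matrix that vanishes on all matrices of rank at most $R$ lies in the ideal generated by the minors of order $R+1$. This is the second fundamental theorem of invariant theory; see De Concini and Procesi (1976).
\item[(R2)] Let $X_g\in\mathbb R^K$ be independent with mean zero and $\sum_g\operatorname{Var}(X_g)=I_K$. On every measurable convex set, the law of $\sum_gX_g$ differs from $\mathcal N(0,I_K)$ by at most $(42K^{1/4}+16)\sum_gE\|X_g\|^3$ (Rai\v{c}, 2019).
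\item[(R3)] For martingale differences $d_j$ and $p\ge2$, $E|\sum_jd_j|^p\le C_pE(\sum_jd_j^2)^{p/2}$ (Burkholder's inequality).
\end{enumerate}
The constants $c$ and $C$ may change from line to line. Let $\cG$ be generated by $\cC$ and all variables of the pilot units. For a given group, let $\cF_t$ be generated by $\cG$ and the $\cF_{i,t}$ of its members. By Assumption \ref{as:1}, the groups are independent given $\cG$, and
\begin{equation}\label{eq:mds}
E[\eps_t\mid\cF_t]=0,\qquad E[\eps_t\eps_t'\mid\cF_t]\ge I_n/\Delta.
\end{equation}

\subsection{Proof of Theorem \ref{th:exact}}

\emph{Sufficiency.} Given $\xi_t$, a term of \eqref{eq:char} is a function of $u_t,\ldots,u_T$ alone and is affine in each of them. Taking conditional expectations given $\xi_T,\xi_{T-1},\ldots,\xi_t$ in turn replaces each $u_s$ by $\mu_s$. The minor then vanishes.

\emph{Necessity.} Let $\mathbb A_t$ be the finite-dimensional space of polynomials in $(u_t,\ldots,u_T)$ that are affine in each $u_s$. Let $\mathbb I_t$ be the subspace of those that vanish whenever $[u_t,\ldots,u_T]$ has rank at most $R$, and fix a linear complement $\mathbb K_t$. Set $\mathbb A_{T+1}=\mathbb K_{T+1}=\mathbb R$, and let $\xi_{T+1}$ be the full data.

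By (R1), an element of $\mathbb I_t$ is a sum of minors times polynomials. A minor is homogeneous of degree one in each of its columns. We may therefore discard all components of degree two or more in some column. It follows that $\mathbb I_t$ is spanned by products of a minor and a polynomial in the remaining columns that is affine in each. Hence a function that lies in $\mathbb I_t$ for each fixed $\xi_t$ has the form \eqref{eq:char}.

We show by backward induction that, for $t=T+1,\ldots,1$, there is an exact function $\phi_t(\xi_t;\cdot)\in\mathbb A_t$ such that $\phi-\phi_t$ has the form \eqref{eq:char}. Start from $\phi_{T+1}=\phi$. Given $\phi_{t+1}$, let $\phi_t(\xi_{t+1};\cdot)$ be its component in $\mathbb K_{t+1}$. The other component has the form \eqref{eq:char}, so $\phi_t$ is exact. It remains to show that $\phi_t$ is free of $W_{t+1}$ and affine in $u_t$.

Fix a history $\xi_t$ and a matrix $\mu=[\mu_{t+1},\ldots,\mu_T]$ of rank at most $R$. Define $\chi(u,W):=\phi_t(\xi_t,u,W;\mu)$. Construct a distribution as follows. Hold $W_1,\ldots,W_t$ at their values in $\xi_t$, and attach independent fair signs to the values of $u_1,\ldots,u_{t-1}$. The history $\xi_t$ then has positive probability. On this history, draw $(u_t,W_{t+1})$ from any finitely supported law with $E[u_t]=0$. Off it, set both to zero. Afterwards set $u_s=\mu_s$ and all remaining regressors to zero.

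This distribution satisfies \eqref{eq:class} with $\mu_1=\cdots=\mu_t=0$. By exactness, $E[\chi(u_t,W_{t+1})]$ is the same for all the laws that may be chosen on $\xi_t$. Take $u_t=\pm u$ with equal probabilities and change $W_{t+1}$ on one atom. This shows that $\chi$ is free of $W$. Now let $\chi_0(u):=\chi(u)-\chi(0)$. The mean-zero law on $\{u,-\lambda u\}$ gives $\chi_0(-\lambda u)=-\lambda\chi_0(u)$ for $\lambda>0$, so $\chi_0$ is homogeneous. Equal weights on $u$, $u'$ and $-u-u'$ then give additivity. Thus $\chi$ is affine.

An element of $\mathbb K_{t+1}$ is determined by its values at matrices of rank at most $R$, so its coefficients are fixed linear combinations of finitely many such values. The coefficients of $\phi_t$ are therefore free of $W_{t+1}$ and affine in $u_t$. This completes the induction. Finally, degenerate distributions with $u_s=\mu_s$ for all $s$ show that $\phi_1(\xi_1;\cdot)\in\mathbb I_1$. \qed

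\subsection{Proof of Theorem \ref{th:size}}

\begin{lemma}\label{le:tile}
Under Assumption \ref{as:1}, consider a tile of an $\ell$-admissible design that starts in period $t_0$. Then (a) $E\|S_{g,b}\|^4\le C\ell^c$; (b) $E[S_{g,b}\mid\cF_{t_0}]=0$; (c) $E[S_{g,b}S_{g,b}'\mid\cF_{t_0}]\ge\Delta^{-R-1}\ell^{-5R-2}I_K$.
\end{lemma}

\begin{proof}
Fix a unit vector $\lambda\in\mathbb R^K$. By \eqref{eq:ident} and the Cauchy--Binet formula,
\begin{equation}\label{eq:CB}
\lambda'S_{g,b}=\sum_{\cJ\subset\cL,\ |\cJ|=R}\det(B_\cJ)\sum_{t\in\cM}\det\big([Z_t\lambda,A]'[u_t,U_\cJ]\big),
\end{equation}
where $B_\cJ$ consists of the rows of $B$ indexed by $\cJ$.

(a) Hadamard's inequality bounds \eqref{eq:CB} by $C\ell^c\|U_{\cM\cup\cL}\|^{R+1}$. Now apply Assumption \ref{as:1}(c).

(b) The $t$th term is linear in each of $u_t$ and $u_s$, $s\in\cJ$, with bounded $\cF_t$-measurable coefficients. Backward conditioning replaces these $R+1$ vectors by vectors in the column space of $\Gamma$, and the determinant vanishes.

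(c) If $p_0$ and $p_1$ are $\cF_s$-measurable and $x$ is any unit vector, \eqref{eq:mds} gives
\begin{equation}\label{eq:step}
E[(p_0+\eps_s'p_1)^2\mid\cF_s]\ge p_0^2+(x'p_1)^2/\Delta .
\end{equation}
Since $\sum_\cJ\det(B_\cJ)^2=\det(B'B)\ge\ell^{-2R}$, there is a $\cG$-measurable set $\cJ_0$ with $\det(B_{\cJ_0})^2\ge\ell^{-3R}$. Index the columns of $X:=A(A'A)^{-1/2}$ as $x_s$, $s\in\cJ_0$.

Apply \eqref{eq:step} to \eqref{eq:CB} repeatedly, moving backward through $\cL$. If $s\notin\cJ_0$, keep the first term on the right, which replaces $u_s$ by $\Gamma f_s$. If $s\in\cJ_0$, keep the second with $x=x_s$, which differentiates with respect to $u_s$ in the direction $x_s$. After each step the result is again affine in each earlier lead period. Only the summand $\cJ=\cJ_0$ survives all $R$ differentiations. Because $Z_t'X=0$, it becomes
\[
\det(B_{\cJ_0})\det(A'A)^{1/2}\sum_{t\in\cM}\lambda'Z_t'u_t.
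\]
One more use of \eqref{eq:step}, in the last period of $\cM$, bounds the conditional second moment of the sum from below by $\ell^{-2}/\Delta$. Together with $\det(A'A)\ge\ell^{-2R}$, this proves (c).
\end{proof}

\paragraph{Proof of the theorem.} Let $\bar b$ be the number of blocks. By Lemma \ref{le:tile}, the $S_{g,b}$ are martingale differences in $b$. Given $\cG$, the $S_g$ are therefore independent with mean zero, and
\[
\Xi:=\sum_gE[S_gS_g'\mid\cG]\ge C^{-1}\ell^{-c}\,G\bar b\,I_K,\qquad E\|S_g\|^4\le C\ell^c\,\bar b^2,
\]
where the second bound uses (R3). Put $X_g:=\Xi^{-1/2}S_g$ and $\kappa:=\sum_gE[\|X_g\|^4\mid\cG]$. The number of blocks cancels, and
\begin{equation}\label{eq:kappa}
E[\kappa]\le C\ell^c/G\le C\ell^{c+1}/N.
\end{equation}

We now work conditionally on $\cG$ and show that the size error is at most $C\kappa^{1/3}$. We may assume that $\kappa\le1/8$. By the Cauchy--Schwarz inequality, $\sum_gE\|X_g\|^3\le(K\kappa)^{1/2}$. So by (R2), the distribution function of $\|\sum_gX_g\|^2$ is within $C\kappa^{1/2}$ of the $\chi^2_K$ distribution function $\mathsf F$.

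Let $\widehat\Xi:=\sum_gX_gX_g'$. By independence, $E\|\widehat\Xi-I_K\|^2\le\kappa$. By Markov's inequality, outside an event of probability $2\kappa^{1/3}$,
\begin{equation}\label{eq:good}
\|\widehat\Xi-I_K\|\le\kappa^{1/3},\qquad\sum_g\|X_g\|^4\le\kappa^{2/3}.
\end{equation}
Under \eqref{eq:good}, $\cT$ lies between $\|\sum_gX_g\|^2/(1+\kappa^{1/3})$ and $\|\sum_gX_g\|^2/(1-\kappa^{1/3})$. Since $x\mathsf F'(x)$ is bounded, $\sup_x|\mathbb P(\cT\le x)-\mathsf F(x)|\le C\kappa^{1/3}$.

Under \eqref{eq:good} we also have $\sum_g\|\widehat\Xi^{-1/2}X_g\|^3\le(4K\sum_g\|X_g\|^4)^{1/2}\le C\kappa^{1/3}$. Applying (R2) under $\mathbb P^*$ gives $|\widehat p-1+\mathsf F(\cT)|\le C\kappa^{1/3}$. Hence $|\mathbb P(\widehat p\le\alpha\mid\cG)-\alpha|\le C\kappa^{1/3}$ for all $\alpha$. Jensen's inequality and \eqref{eq:kappa} complete the proof. \qed

\subsection{Proof of Theorem \ref{th:long}}

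\paragraph{The setup.} Let $\mathcal E\in\cG$ be the event on which $\|H\|+\|H^{-1}\|\le\log m$ and the pilot error in Assumption \ref{as:3} is at most $\min(N,T)^{-\zeta/2}$. Then $\mathbb P(\mathcal E)\to1$. Draw a tile uniformly at random, independently of the data. Adapting the notation of Erd\H{o}s, Knowles and Yau (2013), we write $X\prec x$, or $X=O_\prec(x)$, if
\[
\mathbb P\big(\mathcal E\cap\{\|X\|>m^\epsilon x\}\big)=O(m^{-d})\qquad\text{for all }\epsilon,d>0.
\]
If $X$ carries indices $i$ or $t$, the bound refers to the maximum over the tile and its window $\cP$. The relation is preserved by sums, products and maxima over polynomially many (in $m$) terms that satisfy it uniformly. It follows from $\|X\|_p\le C_px$ for all $p$. We call $X$ \emph{negligible} if $X\prec m^{-d}$ for every $d$, and we ignore subsets of $\mathcal E$ whose probability is $O(m^{-d})$ for every $d$.

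We need one martingale bound. For $\cF_t$-measurable vectors $q_t$, with $t$ ranging over $\cP$, $\cM$ or $\cL$,
\begin{equation}\label{eq:mart}
\sum_t\|q_t\|^2\prec x^2\quad\Longrightarrow\quad\sum_tq_t'\eps_t\prec x.
\end{equation}
To see this, set $q_t$ to zero from the first period in which the running sum of squares exceeds $m^{2\epsilon}x^2$. Order the observations by period and then by unit. By (R3), the $p$th moment of the modified sum is at most $C_p(m^\epsilon x)^pE\max_{i,t}|\eps_{i,t}|^p\le C_pm^4(m^\epsilon x)^p$. Markov's inequality with $p$ large gives \eqref{eq:mart}.

On $\mathcal E$, the share of blocks that contain a period with $\|\widehat f_t-H'f_t\|>m^{-d}$ is at most $Cm^{3+2d}\min(N,T)^{-\zeta}$. This vanishes faster than any power of $1/m$. So $\widehat f_t-H'f_t$ and $\widetilde\delta-\delta_0$ are negligible. Replacing $(f_t,\Psi_t,\gamma_i,\Pi_i)$ by $(H'f_t,H'\Psi_t,H^{-1}\gamma_i,H^{-1}\Pi_i)$ leaves the model and $v_{i,t}$ unchanged, and it alters bounds only by powers of $\log m$. We may therefore take $H=I_R$.

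Let $V_t$ stack the $v_{i,t}'$ of the group, and put $\widetilde W_t:=\Gamma\Psi_t+V_t$. By Assumption \ref{as:2}, each variable listed in its part (a) is $O_\prec(1)$, and for $\cI\in\{\cP,\cM,\cL\}$,
\begin{equation}\label{eq:basic}
(F_\cI'F_\cI)^{-1}\prec|\cI|^{-1},\quad(\Gamma'\Gamma)^{-1}\prec m^{-1},\quad\Gamma'V_t\prec m^{1/2},\quad\sum_{t\in\cI}\widetilde W_t\otimes f_t\prec(m|\cI|)^{1/2}.
\end{equation}
In the next two lemmas, sums over $t$ run over $\cM$.

\begin{lemma}\label{le:weights}
The following hold.
\begin{enumerate}
\item[(a)] $\widehat\Gamma-\Gamma\prec m^{-1}$, $\ \Lambda-\Gamma\prec m^{-1/2}$, $\ A\prec m^{-1/2}$, $\ B\prec m^{-1}$, $\ J-I_R\prec m^{-1}$, and $Z_t'\widehat\Gamma=0$.
\item[(b)] $Z_t-V_t\prec1$ and $\sum_tZ_t\otimes f_t\prec m^2$.
\item[(c)] $\sum_t(Z_t-V_t)'\eps_t\prec m^{3/2}$, $\ \sum_tZ_t'\eps_t\prec m^2$, $\ \sum_tZ_t\otimes A'\eps_t\prec m^{3/2}$, and $\sum_tZ_t\otimes\eps_t\prec m^{5/2}$.
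\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:basic}, $\widehat F_\cI(\widehat F_\cI'\widehat F_\cI)^+$ equals $F_\cI(F_\cI'F_\cI)^{-1}$ up to a negligible term. Its singular values are within a factor $m^\epsilon$ of $|\cI|^{-1/2}$. Thus $B$ is not clipped and $B\prec m^{-1}$. By \eqref{eq:mart}, the entries of $\widehat\Gamma-\Gamma$ are $O_\prec(m^{-3/2})$ and those of $\Lambda-\Gamma$ are $O_\prec(m^{-1})$. Each matrix has $mR$ entries, which gives the first two bounds. The singular values of $\widehat\Gamma$ are then within a factor $m^\epsilon$ of $m^{1/2}$. So $A$ is not clipped, $A\prec m^{-1/2}$, $A'\widehat\Gamma=I_R$ and $Z_t'\widehat\Gamma=0$. Finally, $J-I_R=A'(\Lambda-\widehat\Gamma)\prec m^{-1}$.

(b) The regression on $\widehat f_s$ in the definition of $Z_t$ removes $\Pi_i'f_t$ up to a negligible term. By \eqref{eq:basic},
\[
\sum_{s\in\cP}\widetilde W_s\,f_s'(F_\cP'F_\cP)^{-1}f_t\prec m^2m^{-3}.
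\]
The matrix to be clipped is $O_\prec(m^{1/2})$, so clipping changes it by at most $K^{1/2}m^{-4}$. Hence
\[
Z_t=M_A\widetilde W_t+O_\prec(m^{-1}).
\]
As $M_A$ does not depend on $t$, \eqref{eq:basic} gives $\sum_tZ_t\otimes f_t\prec m^2+m^3m^{-1}$. By (a), $M_A-M_\Gamma\prec m^{-3/2}$. Also $M_\Gamma\widetilde W_t=V_t-\Gamma(\Gamma'\Gamma)^{-1}\Gamma'V_t=V_t+O_\prec(1)$. Therefore $Z_t-V_t\prec1$.

(c) By (b), every entry of $Z_t$ is $O_\prec(1)$. The matrices $Z_t$, $V_t$ and $A$ are $\cF_t$-measurable, so \eqref{eq:mart} applies to each entry of the four sums. It gives the first two bounds directly. The third sum has $O(m)$ entries of order $O_\prec(m)$, and the fourth has $O(m^2)$ entries of order $O_\prec(m^{3/2})$.
\end{proof}

\begin{lemma}\label{le:expand}
At $\delta=\delta_0$, we have $S_{g,b}-\sum_tV_t'\eps_t\prec m^{3/2}$ and $\partial S_{g,b}/\partial\delta'+\sum_tV_t'V_t\prec m^{7/2}$.
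\end{lemma}

\begin{proof}
For any vectors $e_t$ and any matrix $X$ that does not depend on $t$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\Big\|\sum_tZ_t'Xe_t\Big\|\le\|X\|\,\Big\|\sum_tZ_t\otimes e_t\Big\|.
\end{equation}
By Lemma \ref{le:weights}(a), the operator norm of $Q$ is $O_\prec(1)$, and
\begin{equation}\label{eq:ZQ}
Z_t'Q=\det(J)Z_t'-Z_t'(\Lambda-\widehat\Gamma)\adj(J)A'.
\end{equation}
Since $Q\Lambda=0$, we have $Qu_t=Q\eps_t-Q(\Lambda-\Gamma)f_t$. Therefore
\[
S_{g,b}=\det(J)\sum_tZ_t'\eps_t-\sum_tZ_t'(\Lambda-\widehat\Gamma)\adj(J)A'\eps_t-\sum_tZ_t'Q(\Lambda-\Gamma)f_t.
\]
By Lemma \ref{le:weights}, the first term is $\sum_tV_t'\eps_t+O_\prec(m^{3/2})$. By \eqref{eq:CS}, the second is $O_\prec(m^{-1/2}m^{3/2})$ and the third is $O_\prec(m^{-1/2}m^2)$. This proves the first claim.

Let $\partial_h$ denote the derivative at $\delta_0$ in a unit direction $h$. Then
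\[
\partial_hS_{g,b}=-\sum_tZ_t'QW_th+\sum_tZ_t'(\partial_hQ)\Gamma f_t+\sum_tZ_t'(\partial_hQ)\eps_t.
\]
We have $\partial_h\Lambda\prec m^{3/2}m^{-1}$ and $\partial_hJ\prec1$, so the operator norm of $\partial_hQ$ is $O_\prec(1)$. Thus $\partial_hQ$ and $(\partial_hQ)\Gamma$ are $O_\prec(m^{1/2})$, and by \eqref{eq:CS} the last two sums are $O_\prec(m^3)$. By \eqref{eq:ZQ}, $Z_t'QW_t-Z_t'W_t\prec1$, which contributes $O_\prec(m^3)$ in total.

It remains to evaluate $\sum_tZ_t'W_t$. By Lemma \ref{le:weights}(b), the component $\Pi_i'f_t$ of $W_t$ contributes $O_\prec(m^{1/2}m^2)$. The component $\Gamma\Psi_t$ contributes $\sum_tZ_t'(\Gamma-\widehat\Gamma)\Psi_t\prec m^{5/2}$. The component $V_t$ contributes $\sum_tV_t'V_t+\sum_t(Z_t-V_t)'V_t$, and the last sum is $O_\prec(m^{7/2})$.
\end{proof}

\paragraph{Summing over tiles.} The weights are bounded by $m^4$. By Assumption \ref{as:2}(a), the coefficients of the polynomial $h\mapsto S_{g,b}(\delta_0+h)$ therefore have $L^4$ norm $O(m^c)$. The same holds for the two remainders in Lemma \ref{le:expand}, which we call $r_{g,b}$ and $\bar r_{g,b}$. Combining this with that lemma through the Cauchy--Schwarz inequality gives, on average over tiles,
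\[
E[1_{\mathcal E}\|r_{g,b}\|^2]=o(m^4),\qquad E[1_{\mathcal E}\|\bar r_{g,b}\|]=o(m^4).
\]
There are at most $NT/m^4$ tiles. By Lemma \ref{le:tile}(b), the $r_{g,b}$ are martingale differences in $b$, and they are independent over $g$ given $\cG$. Hence they are conditionally uncorrelated, and
\begin{equation}\label{eq:orth}
E\Big[1_{\mathcal E}\Big\|\sum_{g,b}r_{g,b}\Big\|^2\Big]=E\Big[1_{\mathcal E}\sum_g\Big\|\sum_br_{g,b}\Big\|^2\Big]=o(NT).
\end{equation}
This is the step that removes the need for a rate condition.

Let $S_g^o$ be the sum of $v_{i,t}\eps_{i,t}$ over the main windows of the tiles of group $g$. These windows omit a non-random set of $o(NT)$ observations, so $\sum_gS_g^o=\sum_{i,t}v_{i,t}\eps_{i,t}+o_P(\sqrt{NT})$. Given $\cC$, the $S_g^o$ are independent with mean zero, and their total variance is $NT(\Omega+o_P(1))$. By (R3), $(NT)^{-2}\sum_gE\|S_g^o\|^4\le Cm/N\to0$. Lyapunov's theorem, Chebyshev's inequality and \eqref{eq:orth} now give, at $\delta_0$,
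\begin{equation}\label{eq:limits}
\frac{S}{\sqrt{NT}}=\frac{\sum_{i,t}v_{i,t}\eps_{i,t}}{\sqrt{NT}}+o_P(1)\to_d\mathcal N(0,\Omega),\qquad\frac{\widehat\Omega}{NT}\to_p\Omega,\qquad\frac{\max_g\|S_g\|^2}{NT}\to_p0.
\end{equation}
Similarly, $(NT)^{-1}\sum_{i,t}v_{i,t}v_{i,t}'\to_p\Sigma$ by conditional independence, so $(NT)^{-1}\partial S(\delta_0)/\partial\delta'\to_p-\Sigma$. On the unit ball around $\delta_0$, the second derivatives of $S/(NT)$ are $O_P(m^c)$. With $\rho:=m^{-c-1}$, it follows that
\begin{equation}\label{eq:jac}
\sup_{\|\delta-\delta_0\|\le\rho}\big\|(NT)^{-1}\partial S(\delta)/\partial\delta'+\Sigma\big\|\to_p0.
\end{equation}

\paragraph{The estimator and the test.} We have $S(\delta_0)/(NT)=O_P((NT)^{-1/2})=o_P(\rho)$. By \eqref{eq:jac}, with probability tending to one, the map $\delta\mapsto\delta+\Sigma^{-1}S(\delta)/(NT)$ is a contraction of the ball of radius $\rho$ around $\delta_0$ into itself. So $S$ has exactly one root in that ball, and this root is within $O_P((NT)^{-1/2})$ of $\delta_0$. As $\widetilde\delta-\delta_0=o_P(\rho)$, it is the root nearest to $\widetilde\delta$. The expansion of $\widehat\delta$ and the consistency of the Jacobian follow from \eqref{eq:limits} and \eqref{eq:jac}. So does $S(\delta_h)/\sqrt{NT}\to_d\mathcal N(-\Sigma h,\Omega)$.

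Uniformly over bounded $h$, the bound on the polynomial coefficients gives
\[
\frac1{NT}\sum_g\|S_g(\delta_h)-S_g(\delta_0)\|^2=O_P\Big(\frac{m^cG\bar b^2}{(NT)^2}\Big)=O_P(m^c/N)=o_P(1).
\]
The last two limits in \eqref{eq:limits} therefore also hold at $\delta_h$ and at $\widehat\delta$. This yields the limit of $\cT(\delta_h)$, and (R2) yields that of $\cT^*(\delta_h)$. \qed

\subsection{Proof of Corollary \ref{co:env}}

Define $\mathbb P_h$ by changing the slope to $\delta_h$, the loadings to $\gamma_i-\Pi_ih/\sqrt{NT}$ and the factors to $f_t-\Psi_th/\sqrt{NT}$. Keep the law of the common shocks and of the $\eta_i$, the normal errors, and the conditional law of each $w_{i,t}$ given $\cF_{i,t-1}$ and $y_{i,t-1}$. Since Assumption \ref{as:1} does not restrict the regressors, $\mathbb P_h$ satisfies it for a fixed $\Delta$. The conditional mean of $y_{i,t}$ changes by
\[
d_{i,t}=\frac{h'v_{i,t}}{\sqrt{NT}}+\frac{h'\Pi_i'\Psi_th}{NT}.
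\]
Under the original law, the log-likelihood ratio therefore satisfies
\[
\sigma^{-2}\sum_{i,t}\big(d_{i,t}\eps_{i,t}-d_{i,t}^2/2\big)\to_d\mathcal N(-\tau^2/2,\tau^2),\qquad\tau^2:=h'\Sigma h/\sigma^2.
\]
By the Neyman--Pearson lemma and Le Cam's third lemma, a test with limiting level $\alpha$ under $\mathbb P_h$ has limiting power at most $\Phi(\tau-\Phi^{-1}(1-\alpha))$.

The proof of Theorem \ref{th:size}, applied to the scalars $h'S_g$ and to half-lines, shows that the stated test has the required size. Since $\Omega=\sigma^2\Sigma$, the proof of Theorem \ref{th:long} shows that its statistic converges to $\mathcal N(\tau,1)$. \qed

\subsection{Proof of Theorem \ref{th:short}}

\paragraph{Part (a).} We use $\prec$ with $\mathcal E$ the sure event. As $J_0$ is nonsingular, so is $E[a_ia_i']$. Hence $A=a/m$ is not clipped, $J=J_0+O_\prec(m^{-1/2})$ and $Z_t=M_Az_t+O_\prec(m^{-4})$. Let $\dot Z_t$, $\dot W_t$ and $\dot\eps_t$ stack the dotted variables of a group, and put
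\[
e_t(\delta):=u_t(\delta)-\Lambda(\delta)\theta_t=\dot\eps_t-\dot W_t(\delta-\delta_0).
\]
By the first two identities in \eqref{eq:ident}, for every $\delta$,
\[
(M_Az_t)'Qu_t=\dot Z_t'Qe_t=\det(J)\,\dot Z_t'e_t-\dot Z_t'\Lambda\adj(J)\,A'e_t.
\]
The variable $\dot\eps_{i,t}$ is a linear combination of errors dated $t$ or later. Thus $\dot z_{i,t}\dot\eps_{i,t}$ and $a_i\dot\eps_{i,t}$ have mean zero, and so does $\dot z_{i,t}u_{i,\cL}'$ by construction. At $\delta_0$ this gives $\dot Z_t'e_t\prec m^{1/2}$, $A'e_t\prec m^{-1/2}$ and $\dot Z_t'\Lambda\prec m^{1/2}$. The derivatives of $J$ and $A'e_t$ are $O_\prec(1)$, and those of $\dot Z_t'\Lambda$ are $O_\prec(m)$. By the product rule,
\[
S_g=\det(J_0)\sum_{t\in\cM}\dot Z_t'\dot\eps_t+O_\prec(1),\qquad\frac{\partial S_g}{\partial\delta'}=-m\det(J_0)\Sigma_T+O_\prec(m^{1/2}).
\]
The first remainder has mean zero by Lemma \ref{le:tile}(b) and is independent over $g$. We can therefore sum over groups as in the proof of Theorem \ref{th:long}, with $m$ in place of $m^4$ and $N$ in place of $NT$. At $\delta_0+h/\sqrt N$ we obtain
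\[
S/\sqrt N\to_d\det(J_0)\,\mathcal N(-\Sigma_Th,\Omega_T),\qquad\widehat\Omega/N\to_p\det(J_0)^2\Omega_T,\qquad\max_g\|S_g\|^2/N\to_p0.
\]
Both claims follow.

\paragraph{Part (b).} We may assume that $h=h_N\ne0$. We construct one unit and drop its index. Put $e_t:=y_t-\delta_0w_t-\mu_t$, so that all $w_t$ and $e_t$ are independent standard normal under $\mathbb P_0$. Let
\[
\epsilon:=|h|^{1/(2T+1)},\qquad\rho_t:=\epsilon^{T+1-t},\qquad f_t^\circ:=-h/\rho_t.
\]
Under $\mathbb P_1$, let $\lambda$, $\nu_t$ and $\eps_t$ be independent standard normal, and set recursively
\[
w_t=\frac{\rho_t}{\sigma_{t-1}^2}(\lambda-\widehat\lambda_{t-1})+\Big(1-\frac{\rho_t^2}{\sigma_{t-1}^2}\Big)^{1/2}\nu_t,\qquad e_t=hw_t+\lambda f_t^\circ+\eps_t.
\]
Here $\widehat\lambda_t$ and $\sigma_t^2$ are the mean and variance of $\lambda$ given $(w_s,e_s)_{s\le t}$, with $\widehat\lambda_0=0$ and $\sigma_0^2=1$. This is model \eqref{eq:model} with slope $\delta_0+h$ and one more factor $f_t^\circ$, whose loading is $\lambda$.

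All variables are jointly normal. Given the observed past, $w_t$ is standard normal and has covariance $\rho_t$ with $\lambda$. Given also $w_t$, the loading has mean $\widehat\lambda_{t-1}+\rho_tw_t$ and variance $\sigma_{t-1}^2-\rho_t^2$. Since $h+\rho_tf_t^\circ=0$, the conditional law of $e_t$ is
\[
\mathcal N\big(f_t^\circ\widehat\lambda_{t-1},\;1+(f_t^\circ)^2(\sigma_{t-1}^2-\rho_t^2)\big).
\]
Updating on $e_t$ gives $\sigma_t^2\ge\sigma_{t-1}^2-\rho_t^2-(f_t^\circ)^2$. As $\rho_t\le\epsilon$ and $|f_t^\circ|\le\epsilon^{T+1}$, the recursion is well defined for large $N$, and Assumption \ref{as:1} holds with a fixed $\Delta$. Moreover,
\[
E[\widehat\lambda_{t-1}^2]=1-\sigma_{t-1}^2\le\sum_{s<t}\big(\rho_s^2+(f_s^\circ)^2\big).
\]
By the chain rule, the Kullback--Leibler divergence of $\mathbb P_1$ from $\mathbb P_0$ for the data of one unit is at most
\[
\sum_t\Big[(f_t^\circ)^2\sum_{s<t}\big(\rho_s^2+(f_s^\circ)^2\big)+(f_t^\circ)^4\Big]\le2T^2\epsilon^{4T+4},
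\]
because $|f_t^\circ|\rho_s\le|h|\epsilon=\epsilon^{2T+2}$ for $s<t$. The condition on $h_N$ is equivalent to $N\epsilon^{4T+4}\to0$. Independence over units and Pinsker's inequality complete the proof. \qed

\subsection{Proof of Proposition \ref{pr:pilot}}

Let $\Theta=\Gamma F'$ and $\mathsf E$ be the $N_0\times T$ matrices of common components and errors of the pilot units, and let $W^{(k)}$ be the $k$th regressor matrix. Put $\varrho:=\min(N_0,T)^{-1/4}$. For $s\ne t$, the products $\eps_{i,s}\eps_{i,t}$ have mean zero and are independent over $i$, given $\cC$. So $E\|\mathsf E'\mathsf E\|^2\le C(N_0^2T+N_0T^2)$, and the operator norm of $\mathsf E$ is $O_P(\varrho\sqrt{N_0T})$. By (R3), $\operatorname{tr}(\mathsf E'W^{(k)})=O_P(\sqrt{N_0T})$.

Let $\widetilde\Theta=\widetilde\Gamma\widehat F'$ be the fitted common component, and set
\[
X:=\sum_k(\widetilde\delta-\delta_0)_kW^{(k)}+\widetilde\Theta-\Theta.
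\]
With probability tending to one, non-collinearity gives $N_0T\|\widetilde\delta-\delta_0\|^2\le\Delta\|X\|^2$. Hence $\|\widetilde\Theta-\Theta\|\le O_P(1)\|X\|$. The LS objective at its minimum is at most $\|\mathsf E\|^2$, and $\widetilde\Theta-\Theta$ has rank at most $2R$. Therefore
\[
\|X\|^2\le2\operatorname{tr}(\mathsf E'X)\le O_P(\varrho\sqrt{N_0T})\,\|X\|.
\]
It follows that $\widetilde\delta-\delta_0=O_P(\varrho)$ and $\widetilde\Theta-\Theta=O_P(\varrho\sqrt{N_0T})$. With $D:=\widetilde\Gamma'\Gamma(\Gamma'\Gamma)^{-1}$, Assumption \ref{as:2}(c) gives
\[
F=\Theta'\Gamma(\Gamma'\Gamma)^{-1}=\widehat FD+O_P(\varrho\sqrt T).
\]
Then $D'D=F'F/T+o_P(1)$, so $D$ and $D^{-1}$ are $O_P(1)$. Take $H=D^{-1}$, and note that $\varrho\le\min(N,T)^{-1/8}$. \qed

\end{document}
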